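\documentclass[aps,twocolumn,longbibliography,nofootinbib]{revtex4-2}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\EJ}{\mathbb{E}_J}
\newcommand{\Eeta}{\mathbb{E}_\eta}
\renewcommand{\labelenumi}{(\roman{enumi})}

\begin{document}

\title{Chaos in a uniform magnetic field and instability of ferromagnetic order\\ in spin-glass models with correlated disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The ferromagnetic phase of the Ising model with gauge-correlated bond disorder is known to be unstable under random fields if the Edwards--Anderson model exhibits magnetic-field chaos. The assumed vanishing of the overlap between zero-field and in-field configurations has been proved for $XY$ spins in dimensions $d\leq4$, in a field of random amplitude. We prove it for Ising spins in a strictly uniform field, in every dimension, at every finite temperature, and for every nonzero field strength. The mean squared overlap is of order $1/N$, where $N$ is the number of sites, and this order is optimal. The bonds may be Gaussian, or $\pm J$ with an arbitrarily small fraction of Gaussian bonds, and this fraction may tend to zero with the system size. For the pure $\pm J$ model, we obtain the same bound at zero temperature and a bound exponentially small in the inverse temperature at low temperatures. The same estimates hold for the squared magnetization of the correlated model in a random field $\pm h$, and in fact for any bond distribution with the same frustration statistics. The proof shows that the field-averaged spin correlation depends only weakly on the bonds, by transporting a segment of vacant sites through the lattice, and that gauge symmetry allows such weak dependence only if the correlation is small.
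\end{abstract}
\maketitle

\section{Introduction}

A weak magnetic field is expected to rearrange a spin glass so thoroughly that no overlap with the zero-field configurations remains in the thermodynamic limit. In the droplet picture, this happens because the field destroys the spin-glass phase~\cite{Fisher1988}. In the picture of replica symmetry breaking (RSB), the phase survives, and the effect is called magnetic-field chaos~\cite{Kondor1989,Ritort1994,Billoire2003,AguilarJanita2024}. Chaos in an external field has been proved for certain mean-field models~\cite{Chen2014}. For the Ising Edwards--Anderson (EA) model~\cite{Edwards1975} on a finite-dimensional lattice, we know of no earlier proof.

The question has recently taken a new form through the correlated bond distribution~\cite{Nishimori2024,Nishimori2025}
\begin{equation}
P(d\tau)=2^N\,\frac{e^{\beta_p\sum_b\tau_b}}{Z_\tau(\beta_p)}\prod_b\mu(d\tau_b).
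\label{eq:P}
\end{equation}
Here $b$ runs over the bonds, $Z_\tau$ is the zero-field partition function, and $\mu$ is a symmetric distribution, the $\pm J$ distribution in the original works. These bonds are those of the EA model after a gauge transformation by one of its equilibrium configurations~\cite{Oshima2026,Nishimori2026}. The magnetization of the correlated model in a random field $\pm h$ therefore has the same distribution as the overlap of two replicas of the EA model, one in the uniform field $h$ and the other at zero field~\cite{Nishimori2025}. References~\cite{Nishimori2025,Nishimori2026} conclude that the random field destroys the ferromagnetic order in any dimension, \emph{provided} that this overlap vanishes.

Okuyama, Ohzeki, and Nishimori~\cite{Okuyama2026} (OON hereafter) removed the proviso for the $XY$ gauge glass with $d\leq4$, in a field whose amplitudes follow the Rayleigh distribution, and left the uniform field open. Their argument is of the Imry--Ma type~\cite{Imry1975,AizenmanWehr1990,Dario2024} and holds for every bond configuration. No argument of that generality can work for Ising spins with $d\geq3$, where the pure ferromagnet stays ordered in a weak random field~\cite{BricmontKupiainen1988}.

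In this paper, we use the randomness of the bonds to prove that the overlap vanishes for Ising spins in a strictly uniform field, in every dimension. Table~\ref{tab:range} compares the results. The theorem at finite temperature includes the Gaussian EA model and the $\pm J$ model with an arbitrarily weak Gaussian admixture. For the pure $\pm J$ model, we prove that the overlap vanishes at zero temperature, but at a fixed positive temperature we obtain only an upper bound.

The proof studies the spin correlation averaged over the signs of the field and has two parts. First, gauge symmetry forces this correlation to depend on a long path of bonds unless it is small. This observation is due to Chatterjee~\cite{Chatterjee2023}, who used it to prove bond chaos; see Ref.~\cite{ChenKimSen2024} for positive temperatures. Second, we show that the dependence on the bonds near a site is controlled by the dependence on the field signs near that site, which is summable over sites by orthogonality. Local comparisons of Fourier weights are familiar from the theory of noise sensitivity~\cite{Garban2010}. The difficulty here is that a field of fixed weak amplitude has only two values at each site and cannot fix a spin at finite temperature. We overcome it by means of a segment of vacant sites, which can generate a large continuous field and can be moved along the lattice. The idea of bringing a rare mobile defect to the place where it is needed is borrowed from kinetically constrained models~\cite{Fredrickson1984,Cancrini2008}.

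Section~\ref{sec:results} defines the models and states the results. Section~\ref{sec:reduction} reduces them to a local estimate, which is proved at finite temperature in Sec.~\ref{sec:local} and for the pure $\pm J$ model in Sec.~\ref{sec:pmJ}. Section~\ref{sec:discussion} discusses the consequences and the remaining cases, and Sec.~\ref{sec:summary} is a summary.

\begin{table*}[t]
\caption{\label{tab:range}Range covered by proofs of upper bounds on the mean squared overlap between zero-field and in-field configurations, for a lattice of $N=L^d$ sites and a fixed field strength $h>0$.}
\begin{ruledtabular}
\begin{tabular}{llllll}
Model & Field amplitude & Dimension & Temperature & Bound & Source\\
\hline
$XY$ gauge glass & Rayleigh & $d=3$ & $\beta<\infty$ & $CL^{-1/20}$ & OON~\cite{Okuyama2026}\\
$XY$ gauge glass & Rayleigh & $d=4$ & $\beta<\infty$ & $C(\ln\ln L)^{-1/2}$ & OON~\cite{Okuyama2026}\\
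Ising, Gaussian & uniform & any & $\beta<\infty$ & $C/N$ & Corollary~\ref{cor:main}\\
Ising, $\pm J$ with Gaussian admixture & uniform & any & $\beta<\infty$ & $C/N$ & Corollary~\ref{cor:main}\\
Ising, pure $\pm J$ & uniform & any & $\beta=\infty$ & $C/N$ & Corollary~\ref{cor:main}\\
Ising, pure $\pm J$ & uniform & any & $\beta<\infty$ & $C(L^{-1/2}+e^{-c\beta})$ & Corollary~\ref{cor:main}\\
\end{tabular}
\end{ruledtabular}
\end{table*}

\section{Models and main results}\label{sec:results}

\subsection{Models}

The lattice is $\{1,\dots,L\}^d$ with $d\geq2$ and $L\geq3$, under free or periodic boundary conditions, and $|x-y|$ is the graph distance. For a bond $b=\langle xy\rangle$, we write $S_b=S_xS_y$. Given couplings $J_b$ and fields $H_x$, we denote by $\langle\cdots\rangle_{J,H}$ the average with the weight
\begin{equation}
\exp\Bigl(\beta\sum_bJ_bS_b+\beta\sum_xH_xS_x\Bigr),\qquad S_x=\pm1 .
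\end{equation}
For $\beta=\infty$, it is the uniform average over the ground states. The couplings are independent with a common symmetric distribution $\mu$, and $\EJ$ is their average.

At finite temperature, we assume that there are $a,p\in(0,1]$ such that, for all $t\geq0$,
\begin{equation}
\mu(dJ)\geq pa\,e^{-J^2/a}\,dJ,\qquad \mu(|J|>t)\leq a^{-1}e^{-at^2}.
\label{eq:A}
\end{equation}
The standard Gaussian distribution satisfies this condition with $a=1/4$ and $p=1$. The $\pm J$ distribution ($J_b=\pm1$) in which each bond is replaced by a standard Gaussian one with probability $p$ satisfies it with $a=1/4$ and the same $p$.

Let $\eta_x=\pm1$ be independent symmetric signs, independent of the bonds, and let $\Eeta$ be their average. Our central quantity is the field-averaged correlation
\begin{equation}
f_{ij}(J)=\Eeta\langle S_iS_j\rangle_{J,h\eta}.
\label{eq:f}
\end{equation}
Under the gauge transformation $J^\xi_{xy}=J_{xy}\xi_x\xi_y$ with $\xi_x=\pm1$, we have
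\begin{equation}
\langle S_iS_j\rangle_{J^\xi,H}=\xi_i\xi_j\langle S_iS_j\rangle_{J,\xi H},
\label{eq:gauge}
\end{equation}
and hence $f_{ij}(J^\xi)=\xi_i\xi_jf_{ij}(J)$.

\subsection{Decay of the field-averaged correlation}

\begin{theorem}\label{thm:main}
Assume Eq.~\eqref{eq:A}, and let $h>0$ and $0<\beta<\infty$. There are $c>0$ and $R_0$, depending only on $d$, $a$, $\beta$, and $h$, such that
\begin{equation}
\EJ f_{ij}^2\leq\exp\bigl[-c(\ln R)^{6/5}\bigr]
\end{equation}
for every $L$, whenever $R=|i-j|\geq R_0$ and $p\geq\exp[-(\ln R)^{1/5}]$.
\end{theorem}

The correlation thus decays faster than any power of the distance.

\begin{theorem}\label{thm:pmJ}
For the pure $\pm J$ model and $h>0$, there are $C,c>0$, depending only on $d$ and $h$, such that, for every $L$ and $i\neq j$,
\begin{equation}
\EJ f_{ij}^2\leq
\begin{cases}
Ce^{-c|i-j|}, & \beta=\infty,\\
C\bigl(|i-j|^{-1}+e^{-c\beta}\bigr), & \beta<\infty .
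\end{cases}
\end{equation}
\end{theorem}

\subsection{Consequences for the overlap and the magnetization}

Let $S$ be an equilibrium configuration at inverse temperature $\beta$ in the uniform field $H_x=h$. Let $\sigma$ be an independent zero-field configuration for the same bonds, at any inverse temperature $\beta_p\in[0,\infty]$. Their overlap is $q=N^{-1}\sum_xS_x\sigma_x$. The magnetization is $m=N^{-1}\sum_xS_x$.

We say that a bond distribution $P$ \emph{has the frustration statistics of the EA model} if every bounded gauge-invariant function has the same average under $P$ and under $\EJ$. The distribution~\eqref{eq:P} has this property~\cite{Nishimori2026}, because the average of $2^Ne^{\beta_p\sum_b\tau_b}/Z_\tau(\beta_p)$ over gauge transformations is $1$.

\begin{corollary}\label{cor:main}
Let $P$ have the frustration statistics of the EA model. Then both
\begin{equation}
\EJ\langle q^2\rangle\quad\text{and}\quad\int P(d\tau)\,\Eeta\langle m^2\rangle_{\tau,h\eta}
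\label{eq:two}
\end{equation}
are bounded by
\begin{enumerate}
\item $CN^{-1}\exp[d(\ln p^{-1})^5]$ in the setting of Theorem~\ref{thm:main};
\item $CN^{-1}$ for the pure $\pm J$ model at $\beta=\infty$;
\item $C(L^{-1/2}+e^{-c\beta})$ for the pure $\pm J$ model at $\beta<\infty$.
\end{enumerate}
The constants depend on the same parameters as in the corresponding theorem, and not on $L$, $p$, $\beta_p$, or $P$.
\end{corollary}

\begin{proof}
Put $X(J)=N^{-2}\sum_{i,j}|f_{ij}(J)|$. Replacing $J$ by $J^\eta$, using Eq.~\eqref{eq:gauge} for both replicas, and averaging over $\eta$, we find
\begin{equation}
\EJ\langle q^2\rangle=\frac1{N^2}\sum_{i,j}\EJ\bigl[\langle\sigma_i\sigma_j\rangle f_{ij}\bigr]\leq\EJ X .
\end{equation}
Also, $\Eeta\langle m^2\rangle_{\tau,h\eta}=N^{-2}\sum_{i,j}f_{ij}(\tau)\leq X(\tau)$. Since $X$ is gauge invariant, its average under $P$ is $\EJ X$. It remains to sum $\EJ|f_{ij}|\leq(\EJ f_{ij}^2)^{1/2}$ over $i$ and $j$. In case (i), we use $|f_{ij}|\leq1$ up to the distance $\max\{R_0,\exp[(\ln p^{-1})^5]\}$, and Theorem~\ref{thm:main} gives a convergent sum over $j$ beyond it. Cases (ii) and (iii) follow from Theorem~\ref{thm:pmJ}.
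\end{proof}

At fixed $p$, the order $1/N$ of $\EJ\langle q^2\rangle$ in (i) is optimal. To see this, take a set of at least $N/(2d+1)$ mutually nonadjacent sites, and condition on $J$, $\sigma$, and the spins $S$ outside this set. The remaining spins are independent, with variances at least $\cosh^{-2}(\beta h+\beta\sum_{b\ni x}|J_b|)$, so that $\EJ\langle q^2\rangle\geq c/N$.

The admixture may also vanish with the system size. For $p=\exp[-(\ln L)^{1/6}]$, both quantities in Eq.~\eqref{eq:two} are at most $N^{-1+o(1)}$.

\section{Reduction to a local estimate}\label{sec:reduction}

\subsection{The local estimate}

We fix $i$, $j$, and an integer $\ell$, and write $f=f_{ij}$. Each bond may carry an auxiliary random mark. The pairs consisting of $|J_b|$ and the mark are independent from bond to bond, and independent of the signs $s_b$ of the couplings. The symbol $\E$ denotes the average over couplings and marks.

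A site is called \emph{remote} if its distances from $i$ and from $j$ both exceed $3\ell$. To each remote site $y$ we attach three objects.
\begin{enumerate}
\item A set $Q_y\ni y$ of sites within distance $\ell+1$ of $y$. The set of bonds touching $Q_y$ is denoted by $E_y$.
\item A map $\Pi_y$ that resets some couplings in $E_y$, including all those at $y$, to fixed values. We put $\nabla_yg(J)=g(J)-g(\Pi_yJ)$.
\item An event $\mathcal G_y$ determined by the $|J_b|$ and the marks in $E_y$. When it occurs, $y$ is called \emph{good}.
\end{enumerate}

Let $\mathcal M_y$ be the class of functions
\begin{equation}
G(J,H)=\int\langle S_iS_j\rangle\,d\nu
\label{eq:class}
\end{equation}
of the couplings in $E_y$ and the fields in $Q_y$, where $\nu$ is any signed measure of total variation at most $1$ on all the other couplings and fields. For $G\in\mathcal M_y$, we define
\begin{equation}
g(J)=\Eeta G(J,h\eta),\qquad v(J)=\Eeta\bigl[G(J,h\eta)-g(J)\bigr]^2 .
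\end{equation}
The \emph{local estimate} with constants $\kappa\geq1$ and $\rho\geq0$ is the statement that, for all remote $y$ and all $G\in\mathcal M_y$,
\begin{equation}
\Pr(\mathcal G_y^{c})\leq\ell^{-2d-2},\qquad
\E\bigl[1_{\mathcal G_y}(\nabla_yg)^2\bigr]\leq\kappa\,\E v+\rho .
\label{eq:LE}
\end{equation}
In words, a function that hardly depends on the field signs near $y$ also hardly depends on the bonds at $y$.

\begin{proposition}\label{prop:reduction}
Suppose that Eq.~\eqref{eq:LE} holds and that $\ell$ exceeds a constant depending only on $d$. Let $R\leq|i-j|$ and $n=\lfloor R/(8\ell)\rfloor\geq2$. Then, for every integer $1\leq r\leq n$,
\begin{equation}
\E f^2\leq e^{-n}+\Bigl[\frac{e(3\ell)^{2d}\kappa r}{n}\Bigr]^r+r\bigl[4\kappa(2R+1)^d\bigr]^r\rho .
\label{eq:reduction}
\end{equation}
\end{proposition}

\subsection{Proof of Proposition~\ref{prop:reduction}}

\paragraph{Every path contains many good sites.}
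Consider a path from $y_0=i$ to $j$. Let $y_{t+1}$ be the site that follows the last visit of the path to the ball of radius $3\ell$ around $y_t$. This defines $y_1,\dots,y_{2n}$. Indeed, for $\ell\geq5$ these sites are within distance $2n(3\ell+1)\leq4R/5$ of $i$, and hence at distance at least $R/5>3\ell$ from $j$. They are remote, their mutual distances exceed $3\ell$, and $|y_{t+1}-y_t|=3\ell+1$.

There are at most $(7\ell)^{2dn}$ sequences with these properties. Within one sequence, the sets $E_{y_t}$ are disjoint, so the events $\mathcal G_{y_t}$ are independent. Let $\Omega$ be the event that every such sequence contains at least $n$ good sites. For large $\ell$,
\begin{equation}
\Pr(\Omega^c)\leq(7\ell)^{2dn}\,4^n\,\ell^{-(2d+2)n}\leq e^{-n}.
\label{eq:Omega}
\end{equation}

\paragraph{Gauge symmetry forces dependence on a path.}
We fix the $|J_b|$ and the marks and expand
\begin{equation}
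f=\sum_\omega\hat f(\omega)\prod_{b\in\omega}s_b
\end{equation}
over sets $\omega$ of bonds. Since $f(J^\xi)=\xi_i\xi_jf(J)$, a coefficient vanishes unless $i$ and $j$ are exactly the sites of odd degree in $\omega$. Such a set contains a path from $i$ to $j$, as in Ref.~\cite{Chatterjee2023}.

Let $\mathcal T$ be the family of sets of $r$ remote sites, within distance $R$ of $i$, whose mutual distances exceed $3\ell$. For $T\in\mathcal T$, put $\nabla_T=\prod_{y\in T}\nabla_y$ and $\mathcal G_T=\bigcap_{y\in T}\mathcal G_y$. Each term in the expansion of $\nabla_Tf-f$ is independent of the signs at some site of $T$. Hence $\nabla_Tf$ and $f$ have the same coefficient at every $\omega$ that touches all sites of $T$. On $\Omega$, every $\omega$ with $\hat f(\omega)\neq0$ does so for at least $\binom nr$ sets $T$ consisting of good sites. Parseval's identity gives
\begin{equation}
\binom nr\,\E[1_\Omega f^2]\leq\sum_{T\in\mathcal T}\E\bigl[1_{\mathcal G_T}(\nabla_Tf)^2\bigr].
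\label{eq:path}
\end{equation}

\paragraph{Dependence on bonds is traded for dependence on fields.}
Put $F=\langle S_iS_j\rangle_{J,h\eta}$. Let $A_y$ be the average over $\eta$ in $Q_y$, and $A'$ the average over $\eta$ outside $\bigcup_{y\in T}Q_y$. Then
\begin{equation}
1_{\mathcal G_T}\nabla_Tf=\prod_{y\in T}\bigl(1_{\mathcal G_y}\nabla_yA_y\bigr)A'F ,
\end{equation}
and different factors act on disjoint sets of variables. Equation~\eqref{eq:LE} allows us to replace the factor $1_{\mathcal G_y}\nabla_yA_y$ by $1-A_y$ in the mean square. We do this for one site after another. At each step, with the other variables fixed, the factor acts on $2^{r-1}$ times an element of $\mathcal M_y$, because each of the other factors is a difference of two averages. It follows that
\begin{equation}
\E\bigl[1_{\mathcal G_T}(\nabla_Tf)^2\bigr]\leq\kappa^r\,\E\Eeta F_T^2+r(4\kappa)^r\rho ,
\label{eq:tensor}
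\end{equation}
where $F_T=\prod_{y\in T}(1-A_y)A'F$.

\paragraph{The dependence on fields is summable.}
Now expand $F$ in the orthonormal products $\prod_{x\in W}\eta_x$. The function $F_T$ consists of the terms for which $W$ is contained in $\bigcup_{y\in T}Q_y$ and meets every $Q_y$. Such a set $W$ has at most $r(3\ell)^d$ sites, and all sites of $T$ are within distance $\ell+1$ of it. A given $W$ therefore occurs for at most $\binom{r(3\ell)^{2d}}{r}\leq[e(3\ell)^{2d}]^r$ sets $T$. Since $|F|\leq1$,
\begin{equation}
\sum_{T\in\mathcal T}\Eeta F_T^2\leq\bigl[e(3\ell)^{2d}\bigr]^r .
\label{eq:Bessel}
\end{equation}
Equations~\eqref{eq:Omega}, \eqref{eq:path}, \eqref{eq:tensor}, and \eqref{eq:Bessel}, together with $\binom nr\geq(n/r)^r$ and $|\mathcal T|\leq(2R+1)^{dr}$, prove Eq.~\eqref{eq:reduction}. \qed

\section{The local estimate at finite temperature}\label{sec:local}

We absorb $\beta$ into $J$ and $h$. This preserves Eq.~\eqref{eq:A}, with a different $a$ and the same $p$. In this section, $C$ denotes constants that depend only on $d$, $a$, and $h$, and $\lambda$ is a parameter larger than such a constant.

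\begin{proposition}\label{prop:local}
If $p\geq\exp(-\lambda^{1/6})$, the local estimate~\eqref{eq:LE} holds with
\begin{equation}
\ell=\Bigl\lfloor\exp\frac{a\sqrt\lambda}{2d+4}\Bigr\rfloor,\qquad
\kappa=e^{\lambda^{4/5}},\qquad\rho=e^{-\lambda},
\end{equation}
on every lattice with $L\geq3\ell$.
\end{proposition}

\subsection{Corridors and seeds}\label{sec:corridor}

We use the parameters
\begin{align}
&M=\lambda^{1/4},\qquad K_1=3dM,\qquad K_2=3dK_1,\nonumber\\
&w=\lceil2K_2/h\rceil,\qquad K_3=2wh,\nonumber\\
&\delta=e^{-\theta M},\qquad k=\lceil8\lambda/(\theta M)\rceil ,
\end{align}
where the constant $\theta>0$ is fixed below. Note that $w,K_3\leq CM$, that $K_3\geq K_2$, and that $p\geq\delta$.

The \emph{corridor} of $y$ is a straight line of sites $\pi_0=y,\pi_1,\dots,\pi_\ell$ along the first axis, in a direction in which it fits into the lattice. The set $Q_y$ consists of the corridor and its nearest neighbors. The \emph{segments} are
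\begin{equation}
U_t=\{\pi_t,\dots,\pi_{t+w-1}\}.
\end{equation}
For a set $U$ of sites, $J^U$ is obtained from $J$ by setting all couplings that touch $U$ to zero. We then call $U$ \emph{vacant}. We take $\Pi_yJ=J^{U_0}$.

By Eq.~\eqref{eq:A} and $p\geq\delta$, the distribution $\mu$ dominates $\delta^3$ times the uniform distribution on $[-\delta,\delta]$. We may thus generate the couplings as follows. Each bond is \emph{marked} with probability $\delta^3$. A marked coupling is uniform on $[-\delta,\delta]$, and an unmarked one follows the remaining symmetric part of $\mu$, normalized.

A segment $U_t$ with $t\in\{2w,4w,\dots\}$ and $t\leq\ell-w$ is a \emph{seed} if all bonds touching it are marked. There are at least $\ell/(4w)$ candidates, and they have disjoint sets of bonds. Each is a seed with probability at least $\delta^{6dw}$. Since $wM\leq CM^2=C\sqrt\lambda$, we can fix $\theta$ so small that this probability is at least $\ell^{-1/2}$.

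We define $\mathcal G_y$ as the event that there are at least $k$ seeds and that $|J_b|\leq M$ for all $b\in E_y$. The mean number of seeds is at least $\ell^{1/2}/(4w)\geq2k$. The Chernoff bound and Eq.~\eqref{eq:A} then give
\begin{equation}
\Pr(\mathcal G_y^c)\leq e^{-\ell^{1/2}/(32w)}+C\ell e^{-aM^2}\leq\ell^{-2d-2}.
\end{equation}
This is the first half of Eq.~\eqref{eq:LE}. For the second half, we fix $G\in\mathcal M_y$.

\subsection{Two consequences of analyticity}

The first lemma shows that an approximately periodic dependence on one field is approximately no dependence at all.

\begin{lemma}\label{lem:periodic}
Let $x\in Q_y$, $M\leq K\leq\lambda$, and $\sum_{b\ni x}|J_b|\leq2K/3$. Let $\Phi(u)$ be the value of $G$ at $H_x=u$, with the couplings fixed and the other fields fixed or averaged. If
\begin{equation}
|\Phi(u+h)-\Phi(u-h)|\leq\epsilon\qquad\text{for }|u|\leq K,
\label{eq:periodic}
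\end{equation}
then $|\Phi(u)-\Phi(\infty)|\leq C\lambda(\epsilon+e^{-2\lambda})$ for all $u\geq-K-h$.
\end{lemma}

\begin{proof}
Put $z=e^{-2u}$. Separating the configurations with $S_x=\pm1$, we see that $\Phi$ is a mixture, of total variation at most $1$, of functions
\begin{equation}
\frac{F_++F_-\chi z}{1+\chi z},\qquad|F_\pm|\leq1,\quad0<\chi\leq e^{4K/3}.
\label{eq:Moebius}
\end{equation}
Let $z_1=\frac14e^{-4K/3-2h}$. The difference $\Delta=\Phi(u+h)-\Phi(u-h)$ is analytic in $z$ and bounded by $6$ for $|z|\leq2z_1$. Its Taylor polynomial $\Delta_n$ of degree $n=\lceil3\lambda\rceil$ thus approximates it within $6\cdot2^{-n}\leq6e^{-2\lambda}$ on $[0,z_1]$.

Let $z_0=e^{-2K}$. Since $K\geq\lambda^{1/4}$, we have $z_0/z_1\leq1/(4n^2)$. On $[z_0,z_1]$, Eq.~\eqref{eq:periodic} gives $|\Delta_n|\leq\epsilon+6e^{-2\lambda}$. Markov's inequality for polynomials~\cite{Borwein1995} states that $\|\Delta_n'\|\leq2n^2\|\Delta_n\|/z_1$, where the norm is the maximum on $[0,z_1]$. Applying it on $[0,z_0]$, we obtain
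\begin{equation}
\|\Delta_n\|\leq\epsilon+6e^{-2\lambda}+\tfrac12\|\Delta_n\| .
\end{equation}
Hence $|\Delta|\leq2\epsilon+18e^{-2\lambda}$ for all $u\geq-K$. Starting from any $u\geq-K-h$, at most $C\lambda$ steps of length $2h$ lead to a value $u'\geq K+\lambda$. There, Eq.~\eqref{eq:Moebius} gives $|\Phi(u')-\Phi(\infty)|\leq2e^{-2\lambda}$. Adding the steps proves the lemma.
\end{proof}

The second lemma converts mean squares over the couplings into maxima. If real couplings are shifted by complex numbers $\zeta_b$ with $\sum_b|\zeta_b|\leq1/4$, the correlation becomes $\langle S_iS_je^{Y}\rangle/\langle e^{Y}\rangle$ with $|Y|\leq1/4$. It is analytic and bounded by $e^{1/4}/(2-e^{1/4})<2$. Thus $G-g$ and $\nabla_yg$ are analytic and bounded by $4$ in such a neighborhood of any real point.

\begin{lemma}\label{lem:sup}
Let $\phi$ be an analytic function of $D$ variables, bounded by $4$ for $\sum_b|\zeta_b|\leq1/4$. Let $\phi_n$ be its Taylor polynomial of total degree less than $n$. On the cube $[-u,u]^D$ with $Du\leq1/8$, we have
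\begin{align}
|\phi-\phi_n|&\leq8(4Du)^n,\label{eq:Taylor}\\
\max|\phi|^2&\leq2B\,\overline{|\phi|^2}+512B(4Du)^{2n},\label{eq:sup}
\end{align}
where the bar is the uniform average over the cube and $B=\min\{n^{2D},(3D+3)^n\}$.
\end{lemma}

\begin{proof}
Equation~\eqref{eq:Taylor} is Cauchy's estimate for $z\mapsto\phi(z\zeta)$ on $|z|\leq1/(4Du)$. Next, expand $\phi_n$ in products of orthonormal Legendre polynomials. The one of degree $\alpha$ has maximum modulus $\sqrt{2\alpha+1}$, so the Cauchy--Schwarz inequality gives
\begin{equation}
\max|\phi_n|^2\leq\overline{|\phi_n|^2}\sum_{\alpha_1+\dots+\alpha_D<n}\ \prod_b(2\alpha_b+1).
\end{equation}
The sum is at most $n^{2D}$, because $\sum_{\alpha<n}(2\alpha+1)=n^2$. It is also at most $3^n(D+1)^n$, because $2\alpha+1\leq3^\alpha$. Combining this with Eq.~\eqref{eq:Taylor} proves Eq.~\eqref{eq:sup}.
\end{proof}

\subsection{A vacant segment can be moved}

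Let $V$ be a set of $w+1$ consecutive sites of the corridor, and let $E(V)$ be the set of bonds touching it. Given $J$, we call $J'$ \emph{admissible} if it equals $J$ outside $E(V)$ and $|J'_b|\leq K_3$ on $E(V)$. Let $v_V(J)$ be the maximum of $v(J')$ over admissible $J'$.

\begin{lemma}\label{lem:absorb}
Let $x$ be either end of $V$, and let $U=V\setminus\{x\}$. If $|J_b|\leq M$ for all $b\in E_y$, then
\begin{equation}
|g(J^U)-g(J^V)|\leq C\lambda^22^{w/2}\Bigl(\sqrt{v_V(J)}+e^{-2\lambda}\Bigr).
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal N$ be the set of neighbors of $x$ outside $V$, and let $\bar G$ be $G$ averaged over the field signs outside $V\cup\mathcal N$. Each assignment of the at most $w+2d$ remaining signs has probability at least $2^{-w-2d}$. Hence, for every such assignment and every admissible $J'$,
\begin{equation}
|\bar G(J',h\eta)-g(J')|\leq\epsilon_0\equiv2^{w/2+d}\sqrt{v_V(J)} .
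\label{eq:eps0}
\end{equation}
For $\zeta\in[-K_1,K_1]^{\mathcal N}$, let $J(\zeta)$ be $J^V$ with the coupling between $x$ and $x'\in\mathcal N$ set to $\zeta_{x'}$. Then $J(0)=J^V$, and $J(\zeta^*)=J^U$ for $\zeta^*_{x'}=J_{xx'}$. In $J(\zeta)$, the sites of $U$ are isolated, and their fields play no role.

\emph{Step 1: the segment generates a continuous field on $x$.}
We modify $J(\zeta)$ by putting the coupling $K_3$ on the bonds inside $U$ and a coupling $K'\in[-K_3,K_3]$ on the bond from $U$ to $x$. The result is admissible. We take $\eta=+1$ on $U$. The segment is now a chain dangling from $x$, and its spins can be summed over from the free end.

A spin in the field $u$, attached by a coupling $K'$, passes to its neighbor the field
\begin{equation}
\Theta_{K'}(u)=\frac12\ln\frac{\cosh(K'+u)}{\cosh(K'-u)} .
\end{equation}
For $0\leq u\leq wh$ and large $\lambda$,
\begin{equation}
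u\geq\Theta_{K_3}(u)\geq u-\tfrac12e^{-2(K_3-u)}\geq u-h/2 .
\end{equation}
By induction, the total field on the $t$th site from the free end lies between $(t+1)h/2$ and $th$. For $K'=K_3$, the field passed to $x$ is therefore at least $wh/2\geq K_2$. Since it is continuous and odd in $K'$, it can be given any value $u\in[-K_2,K_2]$.

\emph{Step 2: the spin at $x$ can be fixed.}
Fix the signs on $\mathcal N$, and let $\Phi(u)$ be the value of $\bar G$ for the couplings $J(\zeta)$ and $H_x=u$. By Step 1, for each $|u|\leq K_2$, the numbers $\Phi(u+h)$ and $\Phi(u-h)$ are values of $\bar G$ for the \emph{same} admissible couplings, with $\eta_x=+1$ and $\eta_x=-1$. By Eq.~\eqref{eq:eps0}, they differ by at most $2\epsilon_0$. Since $\sum_{x'}|\zeta_{x'}|\leq2K_2/3$, Lemma~\ref{lem:periodic} applies with $K=K_2$ and compares $\Phi(h)$ with $\Phi(\infty)$.

By Eq.~\eqref{eq:eps0} again, $\Phi(h)$ is within $\epsilon_0$ of $g(J(\zeta))$. In $\Phi(\infty)$, the spin $S_x$ is fixed to $+1$, so the couplings $\zeta_{x'}$ act as fields on $\mathcal N$. Writing $\Gamma(H_{\mathcal N})$ for $\bar G$ with the couplings $J^V$, we conclude that
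\begin{equation}
\bigl|\Gamma(h\eta_{\mathcal N}+\zeta)-g(J(\zeta))\bigr|\leq\epsilon_1\equiv C\lambda(\epsilon_0+e^{-2\lambda})
\label{eq:eps1}
\end{equation}
for all signs $\eta_{\mathcal N}$ and all $\zeta\in[-K_1,K_1]^{\mathcal N}$.

\emph{Step 3: the bonds at $x$ can be removed.}
The second term in Eq.~\eqref{eq:eps1} does not depend on $\eta_{\mathcal N}$. Fix $x'\in\mathcal N$ and the components of $\zeta$ and $\eta_{\mathcal N}$ at the other sites. As a function of $H_{x'}$, the quantity $\Gamma$ then satisfies Eq.~\eqref{eq:periodic} with $K=K_1$ and $\epsilon=2\epsilon_1$. The couplings of $J^V$ at $x'$ have total modulus at most $2dM=2K_1/3$.

Lemma~\ref{lem:periodic} shows that setting $\zeta_{x'}$ to zero changes $\Gamma(h\eta_{\mathcal N}+\zeta)$ by at most $C\lambda(\epsilon_1+e^{-2\lambda})$. We do this for the sites of $\mathcal N$ in turn, starting from $\zeta^*$. Equation~\eqref{eq:eps1} at $\zeta=\zeta^*$ and at $\zeta=0$ completes the proof.
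\end{proof}

Put $V_t=U_t\cup U_{t+1}$. Applied to the two ends of $V_t$, the lemma compares $g(J^{U_t})$ with $g(J^{U_{t+1}})$. The vacant segment thus advances by one site, and the original couplings are restored behind it. Adding these steps gives, for every $t_0\leq\ell-w$,
\begin{equation}
|g(J^{U_{t_0}})-g(J^{U_0})|\leq C\lambda^22^{w/2}\sum_{t=0}^{\ell-w}\Bigl(\sqrt{v_{V_t}(J)}+e^{-2\lambda}\Bigr).
\label{eq:transport}
\end{equation}

\subsection{Many seeds replace one vacant segment}

A seed is only approximately vacant, and the error of order $\delta$ made by treating it as vacant would be far too large. We reduce the error to order $\delta^k$ by combining $k$ seeds. From now on, $\Xi$ denotes factors bounded by $\exp(C\lambda^{3/4}\ln\lambda)$. Examples are $2^k$, $\lambda^{Ck}$, $e^{CM^3}$, and fixed powers of $\ell$.

Suppose that $\mathcal G_y$ occurs, and let $\mathcal S$ be the set of bonds touching the first $k$ seeds. Then $|\mathcal S|\leq2dwk\leq\lambda^2$, and the choice of $k$ gives
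\begin{equation}
(4|\mathcal S|\delta)^k\leq e^{-4\lambda}.
\label{eq:small}
\end{equation}
For a subset $I$ of these seeds, let $J^I$ be obtained from $J$ by making the seeds in $I$ vacant.

We regard $\phi=\nabla_yg$ as a function of the couplings in $\mathcal S$ and expand it around zero. A monomial of degree less than $k$ contains no coupling of at least one seed. Hence the Taylor polynomial satisfies $\sum_I(-1)^{|I|}\phi_k(J^I)=0$. Equations~\eqref{eq:Taylor} and \eqref{eq:small} give
\begin{equation}
|\phi(J)|\leq\sum_{I\neq\emptyset}|\phi(J^I)|+2^{k+3}e^{-4\lambda}.
\label{eq:inclusion}
\end{equation}
For $I\neq\emptyset$, some segment $U_{t_0}$ is exactly vacant in $J^I$. Then $|\phi(J^I)|$ is the left-hand side of Eq.~\eqref{eq:transport} for the couplings $J^I$.

Let $v_t^*$ be the maximum of $v(J')$ over all $J'$ with $|J'_b|\leq K_3$ on $E(V_t)$, $|J'_b|\leq\delta$ on $\mathcal S\setminus E(V_t)$, and $J'_b=J_b$ elsewhere. It bounds $v_{V_t}(J^I)$ for every $I$. Equations~\eqref{eq:transport} and \eqref{eq:inclusion} therefore yield, on $\mathcal G_y$,
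\begin{equation}
(\nabla_yg)^2\leq\Xi\Bigl(\sum_{t=0}^{\ell-w}v_t^*+e^{-4\lambda}\Bigr).
\label{eq:pointwise}
\end{equation}

\subsection{Proof of Proposition~\ref{prop:local}}

It remains to bound the average of $v_t^*$ by that of $v$. Write $E=E(V_t)$, so that $|E|\leq CM$. For each fixed $\eta$, we apply Eq.~\eqref{eq:sup} twice to the function $G(\cdot,h\eta)-g$.
\begin{enumerate}
\item For the couplings in $\mathcal S\setminus E$, we take $u=\delta$ and $n=k$. Then $B\leq(3|\mathcal S|+3)^k\leq\Xi$, and the remainder is at most $\Xi e^{-8\lambda}$ by Eq.~\eqref{eq:small}.
\item For the couplings in $E$, we take $u=1/(8|E|)$ and $n=\lceil3\lambda\rceil$, and center the cube at an arbitrary point of $[-K_3,K_3]^E$. Then $B\leq n^{2|E|}\leq\Xi$, and the remainder is at most $\Xi e^{-4\lambda}$. By Eq.~\eqref{eq:A}, the uniform distribution on this cube is bounded by $\prod_{b\in E}\mu(dJ_b)$ times
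\begin{equation}
\Bigl[\frac{4|E|}{pa}\,e^{(K_3+1)^2/a}\Bigr]^{|E|}\leq e^{CM^3}\leq\Xi .
\end{equation}
\end{enumerate}
Averaging over $\eta$, we obtain
\begin{equation}
v_t^*\leq\Xi\,(\bar v_t+e^{-4\lambda}).
\label{eq:vstar}
\end{equation}
Here $\bar v_t$ is the average of $v$ when the couplings in $E$ are drawn from $\mu$, those in $\mathcal S\setminus E$ are drawn uniformly from $[-\delta,\delta]$, and the others are those of $J$.

The set $\mathcal S$ is determined by the marks. Given the marks, the couplings in $\mathcal S\setminus E$ are indeed independent and uniform on $[-\delta,\delta]$. Hence, on the event that there are at least $k$ seeds, $\bar v_t$ is a conditional expectation of $\int v\prod_{b\in E}\mu(dJ_b)$. This event contains $\mathcal G_y$, and $v\geq0$, so that $\E[1_{\mathcal G_y}\bar v_t]\leq\E v$. Equations~\eqref{eq:pointwise} and \eqref{eq:vstar} now give
\begin{equation}
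\E\bigl[1_{\mathcal G_y}(\nabla_yg)^2\bigr]\leq\Xi\,(\E v+e^{-4\lambda}).
\end{equation}
Since $\Xi\leq e^{\lambda^{4/5}}$ for large $\lambda$, the proposition follows. \qed

\subsection{Proof of Theorem~\ref{thm:main}}

Take $R=|i-j|$ and $\lambda=(\ln R)^{6/5}$. The condition on $p$ in the theorem is that of Proposition~\ref{prop:local}. Both $\ell$ and $\kappa=\exp[(\ln R)^{24/25}]$ are $R^{o(1)}$. In particular, $L\geq R/d\geq3\ell$ for large $R$.

In Proposition~\ref{prop:reduction}, we have $n=R^{1-o(1)}$, and we choose
\begin{equation}
r=\Bigl\lfloor\frac{\lambda}{(2d+2)\ln R}\Bigr\rfloor .
\end{equation}
For large $R$, the second term of Eq.~\eqref{eq:reduction} is at most $R^{-r/2}\leq e^{-\lambda/(8d+8)}$. The third is at most $R^{(d+1)r}e^{-\lambda}\leq e^{-\lambda/2}$, and the first is smaller still. \qed

\section{The pure \texorpdfstring{$\pm J$}{+-J} model}\label{sec:pmJ}

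The pure $\pm J$ model has no seeds. At zero temperature they are not needed, because a suitable choice of the field signs screens a site exactly.

Let $\ell=2\ell_0$, where the integer $\ell_0$ is large enough for Proposition~\ref{prop:reduction} and satisfies
\begin{equation}
\Bigl(1+\frac{h}{4d}\Bigr)^{\ell_0-2}>(2\ell+1)^d .
\label{eq:l0}
\end{equation}
Let $Q_y$ be the ball of radius $\ell$ around $y$, let $\Pi_y$ set the couplings at $y$ to $+1$, and let $\mathcal G_y$ be the sure event. Choose a configuration $\sigma$ on $Q_y$ that minimizes the zero-field energy of the bonds that lie inside $Q_y$ and do not touch $y$. The choice is made without reference to the couplings at $y$.

\begin{lemma}\label{lem:screen}
Let $\eta=\sigma$ on $Q_y$. For any couplings at $y$ and any spins outside $Q_y$, every configuration $S$ that minimizes the energy in $Q_y$ agrees with $\sigma$ on the sphere $|x-y|=\ell_0$.
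\end{lemma}

\begin{proof}
For $0\leq t\leq\ell_0-2$, let $\mathcal A_t$ be the shell $\ell_0-t\leq|x-y|\leq\ell_0+t$. Let $X_t$ be the set of its sites with $S_x\neq\sigma_x$, and $\partial X_t$ the set of bonds leaving $X_t$. These bonds lie inside $Q_y$ and do not touch $y$. Reversing $X_t$ lowers neither the energy of $S$ nor the zero-field energy of $\sigma$, so
\begin{equation}
\sum_{b\in\partial X_t}J_bS_b\geq h|X_t|,\qquad\sum_{b\in\partial X_t}J_b\sigma_b\geq0 .
\end{equation}
We add these inequalities. A bond of $\partial X_t$ with both ends in $\mathcal A_t$ has $S_b+\sigma_b=0$. For $t\geq1$, every other bond of $\partial X_t$ starts in $X_t\setminus X_{t-1}$ and contributes at most $2$. Hence
\begin{equation}
h|X_t|\leq4d\,\bigl(|X_t|-|X_{t-1}|\bigr),
\end{equation}
which implies $|X_t|\geq(1+h/4d)|X_{t-1}|$. If $X_0$ were not empty, Eq.~\eqref{eq:l0} would give $|X_{\ell_0-2}|>|Q_y|$, which is impossible.
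\end{proof}

We now prove Theorem~\ref{thm:pmJ}, with constants depending only on $d$ and $h$. Take $\eta=\sigma$ on $Q_y$. Conditionally on $S=\sigma$ on the sphere, the spins outside the sphere have a distribution that does not depend on the couplings at $y$. At $\beta=\infty$, this condition holds with probability $1$ by Lemma~\ref{lem:screen}.

At finite $\beta$, the energy differences in $Q_y$ take only finitely many values, and we let $\Delta>0$ be the smallest positive one. Conditioning on the spins outside $Q_y$, we see that the condition fails with probability at most $2^{|Q_y|}e^{-\beta\Delta}$. In both cases, every $G\in\mathcal M_y$ satisfies
\begin{equation}
|G(J,h\sigma)-G(\Pi_yJ,h\sigma)|\leq Ce^{-\beta\Delta}.
\end{equation}
As in Eq.~\eqref{eq:eps0}, $|G(J',h\sigma)-g(J')|^2\leq2^{|Q_y|}v(J')$ for $J'=J$ and $J'=\Pi_yJ$. Moreover, $\E\,v(\Pi_yJ)\leq4^d\,\E v$. The local estimate therefore holds with a constant $\kappa$ and $\rho=Ce^{-2\beta\Delta}$.

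For $\beta=\infty$, we have $\rho=0$. We take $R=|i-j|$ and $r=\lfloor n/(e^2(3\ell)^{2d}\kappa)\rfloor$ in Eq.~\eqref{eq:reduction}, which gives $\E f^2\leq e^{-n}+e^{-r}$. For finite $\beta$, we take $r=1$ and $R=\min\{|i-j|,e^{\beta\Delta/d}\}$, which gives $\E f^2\leq C(R^{-1}+e^{-\beta\Delta})$. If $R$ is too small for these choices to be allowed, the claims follow from $|f|\leq1$ by increasing $C$. \qed

\section{Discussion}\label{sec:discussion}

The results have three consequences for the questions raised in Refs.~\cite{Nishimori2025,Nishimori2026,Okuyama2026}.
\begin{enumerate}
\item \textit{Spin-glass order in a uniform field.} Under Eq.~\eqref{eq:A}, a spin-glass phase that survives in a uniform field cannot retain any overlap with the zero-field configurations, in any dimension. The droplet and RSB pictures both anticipate this conclusion, and the proof uses neither. It does not decide whether such a phase exists.
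\item \textit{Instability of the correlated model.} In the cases covered by Corollary~\ref{cor:main}(i) and (ii), an arbitrarily weak random field $\pm h$ leaves no ferromagnetic order in the model~\eqref{eq:P}. No assumption of chaos is needed, and the statement holds both on and off the Nishimori line $\beta=\beta_p$.
\item \textit{Role of the gauge.} Reference~\cite{Nishimori2026} traces this instability to the embedding of an equilibrium configuration. Corollary~\ref{cor:main} shows that every other rule for choosing the gauge from the bonds gives the same absence of order in a random field. The frustration statistics alone are responsible for it.
\end{enumerate}

Several cases remain open. For the pure $\pm J$ model at a fixed positive temperature, we have shown that the limiting mean squared overlap is at most $Ce^{-c\beta}$, but not that it is zero. Our proof of its vanishing needs both weak bonds, for the seeds, and strong bonds, for the chain in Lemma~\ref{lem:absorb}. For the same reason, it does not apply to the $XY$ gauge glass, whose couplings have a fixed magnitude. The symmetry of $\mu$ is used in Eq.~\eqref{eq:path}, so that biased distributions are not covered. Finally, the constants deteriorate rapidly as $h\to0$, and we obtain no useful estimate of the length beyond which the overlap is lost.

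\section{Summary}\label{sec:summary}

For the Ising EA model with Gaussian bonds, or with $\pm J$ bonds and an arbitrarily weak Gaussian admixture, the mean squared overlap between a configuration in a uniform field and one at zero field is of order $1/N$. This holds in every dimension, at every finite temperature, and for every $h>0$. The same upper bound holds for the ground states of the pure $\pm J$ model. Through the gauge correspondence, the instability of the ferromagnetic phase of the correlated model under random fields becomes a theorem in these cases.

The mechanism is a conflict between two properties of the field-averaged correlation. Gauge symmetry makes it depend on a path of bonds joining the two spins. The random signs of the field limit the total strength of this dependence. At large distances, the two are compatible only if the correlation is small.

\end{document}
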